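\documentclass[12pt]{amsart}

\usepackage{amssymb,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bdry}{\partial}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\s}{\vskip.1in}
\newcommand{\n}{\noindent}
\newcommand{\op}{\operatorname}

\begin{document}

\title{Sutures and tightness in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a relative existence theorem for tight contact structures in
dimensions at least five. Any compact piece of a contact manifold can be
replaced by any almost contact piece with the same boundary germ, through
a Liouville cobordism which is trivial over the rest of the manifold. It
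follows that sutured manifolds of these dimensions are subject to no
tautness condition.
\end{abstract}

\maketitle

\section{Introduction and main results}

The aim of this paper is to decide which sutured manifolds of dimension at
least five carry a contact structure with nonzero sutured contact homology,
and to solve the corresponding extension problem for fillable contact
structures. {\em Sutured contact homology} was defined in all odd dimensions
by Colin-Ghiggini-Honda-Hutchings \cite{CGHH}, who also constructed gluing
maps modeled on Gabai's theory of sutured $3$-manifolds \cite{Ga}. In
dimension three there is an existence theorem behind this theory: an
irreducible sutured manifold carries a tight contact structure exactly when
it is {\em taut} \cite{HKM}, and it then carries a Reeb vector field without
contractible orbits \cite{CH}. In higher dimensions,
Borman-Eliashberg-Murphy \cite{BEM} showed that a contact germ extends
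whenever there is no homotopical obstruction, but their extensions are
overtwisted. One would like to know what takes the place of tautness when
the extension is required to be tight. We will see that no condition on the
interior is needed beyond the homotopical one.

All manifolds are oriented, and contact structures are positive and
cooriented. An {\em almost contact structure} on a $(2n+1)$-manifold $N$ is
a complex structure on $\R\oplus TN$ which induces the orientation. A contact
form $\alpha$ determines one up to contractible choice, through the
symplectic form $d(\rho\alpha)$ on the symplectization $(0,\infty)\times N$.
From now on $n\geq 2$.

\subsection{Cutting and regluing contact manifolds}

\begin{defn}
Let $(N,\xi)$ and $(N',\xi')$ be compact contact manifolds. Let $A$ be a
compact codimension zero submanifold of both, which contains a neighborhood
of $\bdry N=\bdry N'$ and on which $\xi=\xi'$. A {\em Liouville cobordism
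from $N$ to $N'$ relative to $A$} is a compact manifold with corners $X$,
together with a $1$-form $\lambda$ such that:
\begin{enumerate}
\item $d\lambda$ is symplectic;
\item $\bdry X$ consists of $-N$, $N'$, and a side, and $\lambda$ restricts
to positive contact forms for $\xi$ and $\xi'$;
\item the Liouville trajectory which starts at $y\in A\subset N$ ends at
$y\in A\subset N'$, and the side is the union of the trajectories which
start on $\bdry N$.
\end{enumerate}
\end{defn}

Such cobordisms can be stacked, after rescaling and inserting a piece of a
symplectization. Our main result is the following:

\begin{thm}\label{thm: main}
Let $(N,\xi)$ be a compact contact manifold and $(N',\eta)$ a compact almost
contact manifold, both of dimension $2n+1\geq 5$. Let $A\neq N'$ be a compact
codimension zero submanifold of both which contains a neighborhood of
$\bdry N=\bdry N'$. Suppose that neighborhoods of $A$ in $N$ and in $N'$ are
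identified so that $\eta=\xi$ on them. Then $\eta$ is homotopic relative to
$A$ to a contact structure $\xi'$ for which there is a Liouville cobordism
from $(N,\xi)$ to $(N',\xi')$ relative to $A$.
\end{thm}

The manifolds $A$, $N$ and $\bdry N$ may be disconnected or empty. Nothing is
assumed about the contact geometry of $\bdry A$.

Contact surgery, in the sense of Eliashberg \cite{El1} and Weinstein
\cite{We}, preserves fillability, but is only available along spheres of
dimension at most $n$. Theorem~\ref{thm: main} removes this restriction.

\begin{cor}
Let $(N^{2n+1},\xi)$ be the boundary of a Liouville domain, and let $N'$ be
obtained from $N$ by surgery along a sphere of any dimension. If $\xi$
extends from the complement of the surgery region to an almost contact
structure on $N'$, then it extends to a Liouville fillable contact structure
on $N'$.
\end{cor}

\begin{proof}
Take $A$ to be the complement of the surgery region, and stack the cobordism
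of Theorem~\ref{thm: main} on the filling of $N$.
\end{proof}

\subsection{Extending tight contact structures}

Call a contact manifold {\em subfillable} if each of its compact subsets has
a neighborhood which admits a codimension zero contact embedding in the
boundary of a Liouville domain. A subfillable contact manifold is tight, by
\cite{Ni} and \cite{BEM}. The following is the tight counterpart of the
extension theorem \cite[Theorem 1.1]{BEM}.

\begin{thm}\label{thm: extension}
Let $M$ be a manifold of dimension $2n+1\geq5$, not necessarily compact, and
let $K\subset M$ be compact. Let $\eta$ be an almost contact structure on $M$
which is a subfillable contact structure on a neighborhood of $K$. Then
$\eta$ is homotopic relative to $K$ to a subfillable, and hence tight,
contact structure on $M$.
\end{thm}

Here $M$ has no boundary; the case $K=\bdry M$ is covered by attaching a
collar. In particular, every almost contact structure on an open manifold of
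dimension at least five is homotopic to a tight contact structure.

\subsection{Sutured contact homology}

Let $M$ be a compact contact manifold with convex boundary. As in
\cite[Section 4.1]{CGHH}, we pass freely between convex and sutured
boundaries, and we write $HC(M)$ or $HC(M,\Gamma,\xi)$ for the sutured contact
homology algebra. The germ of the contact structure along $\bdry M$ determines
a collar $\nu=\bdry M\times[-1,1]$ with a translation invariant contact
structure. This collar also has convex boundary.

\begin{thm}\label{thm: sutured}
Suppose $\dim M=2n+1\geq 5$.
\begin{enumerate}
\item Let $(M,\Gamma)$ be a sutured manifold with the germ of a sutured
contact structure along $\bdry M$, and let $\eta$ be an almost contact
structure extending the germ. Then $\eta$ is homotopic relative to $\bdry M$
to a contact structure $\xi$ with $HC(M,\Gamma,\xi)\neq0$ if and only if
$HC(\nu)\neq0$.
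\item A compact contact manifold $M$ with convex boundary has $HC(M)\neq0$ if
and only if it embeds in a closed contact manifold of the same dimension with
nonzero contact homology.
\end{enumerate}
\end{thm}

Avdek \cite{Av} has shown that $HC(\nu)\neq0$ if and only if the Liouville
fillings $R_+(\Gamma)$ and $R_-(\Gamma)$ of $\Gamma$ induce homotopic
augmentations of its contact homology differential graded algebra. Thus (1)
reduces the existence problem to a comparison of $R_+(\Gamma)$ with
$R_-(\Gamma)$. Assertion (2) is a converse to \cite[Corollary 1.11]{CGHH}.

\s\n{\bf Disclaimer.} Like the definition of $HC$ in \cite{CGHH},
Theorem~\ref{thm: sutured} assumes that the abstract perturbations used for
closed manifolds and their cobordisms \cite{Pa,BH} apply in the sutured
setting once Gromov compactness is known. Theorems~\ref{thm: main} and
\ref{thm: extension} do not use contact homology.

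\subsection{Comparison with earlier work}

All three theorems concern a phenomenon which is absent in dimension three.
For example, the boundary germ of a solid torus with two meridional sutures
embeds in the standard $S^3$ and extends formally, but it has no tight
extension.

In higher dimensions, Bowden-Crowley-Stipsicz \cite{BCS} determined how far
one can go with Weinstein handles alone, and found bordism obstructions.
Conway-Etnyre \cite{CoE} studied surgery along coisotropic spheres, which
need not preserve tightness. The constructions of Lazarev \cite{La} and of
Bowden-Gironella-Moreno-Zhou \cite{BGMZ} produce many new tight contact
structures from given ones. Ajij-Chakraborty-Sen \cite{ACS} showed that every
closed odd-dimensional manifold receives a map of positive degree from a
Liouville fillable one.

The closest result is the theorem of Eliashberg-Murphy \cite{EM}, on which we
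rely. It produces Liouville cobordisms with prescribed topology and ends, but
the negative end must be overtwisted, so it says nothing about tightness. In
Theorem~\ref{thm: main} the negative end is arbitrary. In exchange we do not
control the topology of the cobordism, and we prescribe the positive end only
on $A$ and up to homotopy. We also leave open whether a germ which is merely
tight always has a tight extension.

\subsection{The idea of the proof}

We first apply \cite{EM} after adding an auxiliary overtwisted component $S$
to the negative end. The manifold $S$ has an open book whose monodromy is a
commutator. Therefore $S$ becomes fillable when the normal disks of the
binding are replaced by punctured tori. The result is a spinal open book in
the sense of \cite{LVW}; commutators are used in a similar way in \cite{El2}.

To carry this modification through the cobordism, we extend the binding to a
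symplectic divisor. The divisor has to stay away from $A$, so that it must
turn back inside the positive end, and arranging this is the main step.
Donaldson's method \cite{Do} has been adapted to real hypersurfaces by
Ibort-Mart\'inez-Torres-Presas \cite{IMP}, Mohsen \cite{Mo} and Giroux-Pardon
\cite{GP}, and to the complement of an isotropic submanifold by
Auroux-Gayet-Mohsen \cite{AGM}. Here we must avoid an open set. We use the
convex hypersurface theory of Honda-Huang \cite{HH} to control the place
where the divisor turns back. Uniform transversality is not available there.
As in \cite{Au} we treat transversality as a problem of avoiding a set of
jets, but we solve it by a random choice and the Lov\'asz local lemma.

The modification changes the topology of the positive end, but not its normal
bordism class. Weinstein handles then restore the topology, as in \cite{BCS}.

\s\n{\em Outline of the paper.} Section~\ref{section: prelim} states the
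$h$-principles that we use and introduces hypersurfaces of Stein type.
Section~\ref{section: genus} describes the modification along a divisor, and
Section~\ref{section: divisor} constructs the divisor. We prove
Theorem~\ref{thm: main} in Section~\ref{section: proof}, and
Theorems~\ref{thm: extension} and \ref{thm: sutured} in
Section~\ref{section: applications}.

\section{Preliminaries}\label{section: prelim}

\subsection{Three $h$-principles}

A {\em formal cobordism relative to $A$} is a smooth cobordism from $N$ to
$N'$ which is a product near $A\times[0,1]$, together with an almost complex
structure which is translation invariant there. It induces almost contact
structures on its ends.

\begin{thm}[{\cite[Theorem 1.1]{BEM}}]\label{thm: BEM}
An almost contact structure which is contact near a closed set is homotopic,
relative to that set, to a contact structure.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{EM}}]\label{thm: EM}
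Let $X^{2n+2}$ be a formal cobordism relative to $A$ from $(N,\xi)$ to
$(N',\xi')$, where $\xi$ and $\xi'$ are contact. Suppose that
$X-(A\times[0,1])$ is connected and meets $N'$, and that $\xi$ is overtwisted
on some component of $N-A$. Then $X$ admits the structure of a Liouville
cobordism from $(N,\xi)$ to $(N',\xi')$ relative to $A$.
\end{thm}

This is the theorem of \cite{EM} for sutured cobordisms, which is the setting
in which it is proved; see \cite[Section 2.1]{EM}.

\begin{thm}[{\cite{El1}, \cite[Theorem 13.1]{CE}}]\label{thm: Eliashberg}
Let $Z^{2n+2}$ be a formal cobordism relative to $A$ from a contact manifold
to $(N',\eta)$. If $Z$ is built from its negative end by attaching handles of
index at most $n+1$ away from $A$, then it admits a Weinstein structure
relative to $A$ which induces on $N'$ a contact structure homotopic to $\eta$
relative to $A$.
\end{thm}

We will often work with stable complex structures. The following two facts
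allow us to return to unstable ones.

\begin{lemma}\label{lemma: destabilize}
Let $Z^{2n+2}$ be a compact stably complex manifold. Suppose the stable
structure is induced by an almost complex structure along a compact
codimension zero submanifold $B\subset\bdry Z$, and that each component of $Z$
has a boundary point outside $B$. Then this almost complex structure extends
to one on $Z$ which induces the stable structure.
\end{lemma}

\begin{proof}
Up to homotopy, $Z$ is built from $B$ with cells of dimension at most $2n+1$,
and the map $SO(2n+2)/U(n+1)\to SO/U$ is $(2n+1)$-connected.
\end{proof}

\begin{thm}[{\cite[Theorem 1.2 and Lemma 3.6]{BCS}}]\label{thm: BCS}
An almost contact structure on $S^{2n+1}$ whose stabilization extends over
the ball is homotopic to a Stein fillable contact structure.
\end{thm}

\subsection{Hypersurfaces of Stein type}

Let $(E,\omega)$ be a symplectic vector space of dimension $2r$. We call a
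real-linear map $\theta=\theta_1+i\theta_2\colon E\to\C$ {\em positive} if
$\omega^{r-1}\wedge\theta_1\wedge\theta_2>0$. Equivalently, $\theta_2(v)>0$,
where $\imath_v\omega=-\theta_1$. We use two elementary facts:
\begin{itemize}
\item For a compatible complex structure, $\theta$ is positive if and only if
$|\theta^{1,0}|>|\theta^{0,1}|$.
\item If $\theta$ is positive, then the compatible complex structures for
which $\theta$ is complex-linear form a nonempty contractible space. Indeed,
such a structure is arbitrary on the symplectic subspace $\ker\theta$ and is
determined on its symplectic complement.
\end{itemize}

\begin{defn}
A closed hypersurface $H$ in a contact manifold $(N,\xi)$ is of {\em Stein
type} if there are real functions $b,h$ near $H$, with $H=b^{-1}(0)$ a regular
level, and a compatible complex structure on $\xi|_H$, such that $db+i\,dh$ is
complex-linear on $\xi|_H$.
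\end{defn}

We may replace $(b,h)$ by $(-b,-h)$, so $b$ can be chosen positive on either
side of $H$.

\begin{lemma}\label{lemma: Stein type}
Every closed cooriented hypersurface is isotopic, within any given tubular
neighborhood, to one of Stein type.
\end{lemma}

\begin{proof}
By the approximation theorem of Honda-Huang \cite{HH} (see also \cite{EP}), we
may assume that $H$ is convex and that its characteristic foliation has
nondegenerate zeros and is gradient-like for a Morse function $h$. Choose an
$\R$-invariant neighborhood $H\times\R$ inside the given one, with
$\R$-coordinate $t$. Let $b=t$, and extend $h$ independently of $t$. The
characteristic foliation is directed by the vector field $v\in\xi|_H$ with
$\imath_vd\alpha|_\xi=-db|_\xi$. Choose the sign of $h$ so that $dh(v)>0$
wherever $v\neq0$. Then $(db+i\,dh)|_\xi$ is positive at those points.

Let $p$ be a zero of $v$. On $U\times\R$, where $U\subset H$ is a small ball
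about $p$, we may take $\alpha=\pm dt+\beta$ with $\beta$ a Liouville form on
$U$. Under the projection $\xi\simeq TU$ we have $db=\mp\beta$, and $\pm v$ is
the Liouville vector field. Thus $(\beta,\pm h)$ is a Weinstein structure on
$U$. By \cite[Proposition 12.12]{CE}, after a Weinstein homotopy with compact
support in $U$ it is Stein near $p$; that is, $\beta=\mp dh\circ J$ near $p$
for a compatible $J$. By Moser's argument we may assume that $\beta$ is
changed by the differential of a compactly supported function. Such a change
is realized by replacing $U$ with a graph in $U\times\R$ and shifting $t$
accordingly. We then have $dh=-db\circ J$ on $\xi$ near $p$, which says that
$db+i\,dh$ is complex-linear there.

Do this at each zero. By the second fact above, $J$ extends over the rest of
$H$ so that $db+i\,dh$ remains complex-linear.
\end{proof}

\section{Adding genus along a divisor}\label{section: genus}

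\subsection{The operation}

\begin{defn}
A function $u\colon Y\to\C$ on a compact contact manifold $(Y,\xi)$ is {\em
positive} if $u=1$ near $\bdry Y$ and $du|_\xi$ is positive at each zero of
$u$. A function $u\colon X\to\C$ on a Liouville cobordism is {\em positive}
if $u=1$ near the side, $du$ is positive at each zero of $u$, and the
restrictions of $u$ to both ends are positive.
\end{defn}

Let $\Sigma_0$ be a compact surface of genus one with one boundary component,
and let $\Sigma=\Sigma_0\cup([0,\infty)\times S^1)$. Fix a smooth proper map
$F\colon\Sigma\to\C$ which vanishes on $\Sigma_0$ and restricts to an
orientation preserving diffeomorphism $\Sigma-\Sigma_0\to\C-\{0\}$ of the form
$(t,\vartheta)\mapsto r(t)e^{i\vartheta}$. Fix also a $1$-form $\beta$ on
$\Sigma$ with $d\beta>0$. For a positive function $u$ on $M=X$ or $Y$, set
$$M_u=\{(x,p)\in M\times\Sigma~|~u(x)=F(p)\}.$$
This is a regular zero set of $u-F$, and we orient it accordingly. We call
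$u^{-1}(0)\times\Sigma_0$ the {\em core}. The projection $M_u\to M$ maps the
complement of the core diffeomorphically onto $M-u^{-1}(0)$, preserving the
orientation. In other words, each normal disk of $u^{-1}(0)$ has acquired a
handle.

\begin{lemma}\label{lemma: genus}
Let $\varepsilon>0$ be sufficiently small.
\begin{enumerate}
\item If $u$ is positive on $(Y,\ker\alpha)$, then $\alpha+\varepsilon\beta$
is a positive contact form on $Y_u$.
\item If $u$ is positive on a Liouville cobordism $(X,\lambda)$, then
$(X_u,\lambda+\varepsilon\beta)$ is a Liouville cobordism between the contact
manifolds given by (1).
\end{enumerate}
On any open set where $u=1$, the manifold and the $1$-form are unchanged.
\end{lemma}

\begin{proof}
Since $\Sigma$ is a surface,
\begin{align*}
(d\lambda+\varepsilon d\beta)^{n+1}&=d\lambda^{n+1}
+\varepsilon(n+1)\,d\lambda^n\wedge d\beta,\\
(\alpha+\varepsilon\beta)\wedge(d\alpha+\varepsilon d\beta)^n
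&=\alpha\wedge d\alpha^n
+\varepsilon\left(n\,\alpha\wedge d\alpha^{n-1}\wedge d\beta
+\beta\wedge d\alpha^n\right).
\end{align*}
In each line the first term is positive off the core and zero on the core.
Along the core $dF=0$, so the tangent space is $T(u^{-1}(0))\oplus T\Sigma$.
In particular $d\alpha^n=0$ there, since the zero set in $Y$ has dimension
$2n-1$. The positivity of $u$ now shows that in each line the coefficient of
$\varepsilon$ is positive along the core. By compactness both forms are
positive for small $\varepsilon$. Finally, $p$ is constant wherever $u=1$.
\end{proof}

\subsection{An overtwisted manifold which becomes fillable}

\begin{lemma}\label{lemma: model}
There exist a closed overtwisted contact manifold $(S^{},\ker\alpha_S)$ of
dimension $2n+1$ and a positive function $f\colon S\to\C$ such that:
\begin{enumerate}
\item the Reeb vector field of $\alpha_S$ is tangent to $f^{-1}(0)$;
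\item for all small $\varepsilon>0$, $(S_f,\alpha_S+\varepsilon\beta)$ is the
boundary of a Liouville domain.
\end{enumerate}
These properties persist if $\alpha_S$ is multiplied by a positive constant.
\end{lemma}

\begin{proof}
Let $(W,\lambda_W)$ be the plumbing of two copies of $D^*S^n$, and let
$\tau_1,\tau_2$ be the Dehn twists along the zero sections. The contact open
book \cite{Gi} with page $W$ and monodromy $\tau_1^{-1}\tau_2$ is a negative
stabilization, and so is overtwisted by \cite[Theorem 1.1]{CMP}. By the braid
relation \cite{Se,KS}, $\tau_2$ is isotopic to $g\tau_1g^{-1}$, where
$g=\tau_1\tau_2$. Hence the monodromy is isotopic to a commutator of
symplectomorphisms supported in $\op{int}(W)$. These change $\lambda_W$ by
differentials of compactly supported functions, because $H^1(W,\bdry W)=0$.

Let $\widehat W$ be the completion of $W$. There is then a
$\widehat W$-bundle $P\to\Sigma$, trivialized outside $W$, whose monodromy
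along $\bdry\Sigma_0$ is this commutator. It carries a $1$-form $\lambda_P$,
equal to $\lambda_W$ outside $W$, such that $d\lambda_P$ is locally the
pullback of $d\lambda_W$. To see this, write $\Sigma_0$ as a disk with two
bands. Use $\lambda_W$ over the disk. Over a band whose holonomy changes
$\lambda_W$ by $dj$, use $\lambda_W+d(\chi j)$, where $\chi$ increases from $0$
to $1$ along the band. Finally pull back by a smooth map $\Sigma\to\Sigma_0$,
homotopic to a retraction, which sends $(t,\vartheta)$ to
$\vartheta\in\bdry\Sigma_0$ on the end.

Using $F$, regard $P|_{\Sigma-\Sigma_0}$ as a bundle over $\C-\{0\}$, and
extend its trivialized part over $0$. Let $z$ be the coordinate on $\C$, and
put $\lambda_\C=|z|^2d\vartheta$. Let $q\colon\widehat W\to[0,\infty)$ be a
proper function which vanishes on $W$, and which outside $W$ is a function of
the radial coordinate with positive derivative. For a large constant $C$, set
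$$S=\{q+|z|^2=1\},\qquad\alpha_S=\lambda_P+C\lambda_\C,\qquad f=z.$$
This is the usual model for the contact open book. The form is contact where
$q>0$ because the product Liouville vector field is transverse to $S$, and
where $q=0$ because $C$ is large. Near $z=0$ it has the form
$\kappa(|z|^2)\,\lambda_W|_{\bdry W}+C\lambda_\C$ with $\kappa>0$. Hence $f$ is
positive and (1) holds.

Now consider the compact domain
$$Q=\{q+|F|^2\leq1\}\subset P,\qquad
\lambda_Q=\lambda_P+CF^*\lambda_\C+\varepsilon\beta.$$
The form $\sigma=CF^*d\lambda_\C+\varepsilon d\beta$ is a positive area form
on $\Sigma$, and $d\lambda_P^{n+1}=0$. Therefore
$d\lambda_Q^{n+1}=(n+1)\,d\lambda_P^n\wedge\sigma>0$. The oriented boundary of
$Q$ is $S_f$, where $\lambda_Q$ restricts to $\alpha_S+\varepsilon\beta$. This
is a positive contact form by Lemma~\ref{lemma: genus}, which proves (2).
\end{proof}

\subsection{Restoring the topology}

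\begin{prop}\label{prop: return}
Let $(Y^{2n+1},\xi_1=\ker\alpha)$ be a compact contact manifold, and let
$A\subset Y$ be a compact codimension zero submanifold containing a
neighborhood of $\bdry Y$. Let $u$ be a positive function on $Y$ which equals
$1$ near $A$. Let $\eta$ be an almost contact structure on $Y$ which is stably
homotopic to $\xi_1$ relative to a neighborhood of $A$. Then for small
$\varepsilon$ there is a Liouville cobordism relative to $A$ from
$(Y_u,\xi_u=\ker(\alpha+\varepsilon\beta))$ to $(Y,\xi')$, where $\xi'$ is
homotopic to $\eta$ relative to $A$.
\end{prop}

\begin{proof}
{\bf Step 1.} We construct a normal bordism. Let $\Delta\subset\C-\{1\}$ be a
closed disk about $0$ consisting of regular values of $u$. Let $B\subset\R^3$
be obtained from $\C\times[0,1]$ by attaching a $1$-handle along
$\op{int}(\Delta)\times\{0\}$. Identify its lower boundary with $\Sigma$, so
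that $F$ is the identity outside $\Delta$. Choose a smooth map $G\colon B\to\C$
which equals $F$ on $\Sigma$, equals the projection on $\C\times\{1\}$ and on
$(\C-\Delta)\times[0,1]$, and sends the rest of $B$ into $\Delta$. Then
$$Z=\{(y,p)\in Y\times B~|~u(y)=G(p)\}$$
is a compact cobordism from $Y_u$ to $Y$ which is a product near $A$. The
projection $r\colon Z\to Y$ is a retraction onto the positive end.

The normal bundle of $Z$ is trivialized by $d(u-G)$, and $B$ is framed by its
embedding in $\R^3$. Thus
\begin{equation}\label{eqn: normal}
TZ\oplus\C\simeq r^*(\R\oplus TY)\oplus\C.
\end{equation}
Give $Z$ the stable complex structure pulled back from $\xi_1$. On the positive
end this is the stabilization of $\xi_1$, and hence of $\eta$.

On the negative end it is the stabilization of $\xi_u$. Indeed, $Y_u$ is a
contact submanifold of $(Y\times\Sigma,\alpha+\varepsilon\beta)$, whose
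symplectic normal bundle is trivialized as an oriented plane bundle by
$d(u-F)$. So the isomorphism $TY_u\oplus\C\simeq TY\oplus T\Sigma$ identifies
the complex structures given by $\xi_u\oplus\C$ and $\xi_1\oplus T\Sigma$, up
to homotopy. Moreover, the framing of $\R\oplus T\Sigma$ induced from $B$ is
homotopic to the stabilization of a complex framing of $T\Sigma$. This is
because $\Sigma$ has the homotopy type of a graph and
$\pi_1(SO(2))\to\pi_1(SO(3))$ is onto. The homotopy can be taken constant at
the point $F^{-1}(1)$, so all of these identifications are the standard ones
near $A$.

\s\n{\bf Step 2.} We remove the handles of high index. Let $M$ be a component
of $\overline{Y-A}$, and let $Z_M=r^{-1}(M)$. By \eqref{eqn: normal},
$r\colon Z_M\to M$ is a normal map. By surgery below the middle dimension in
the interior of $Z_M$ \cite[Theorem 1.2]{Wa1}, we can make it
$(n+1)$-connected. The stable complex structure persists, since it is pulled
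back from $M$. As $r$ is a retraction, the pair $(Z_M,M)$ is now $n$-connected.
Since $n\leq\dim Z_M-4$, \cite[Theorem 3]{Wa2} shows that $Z_M$ is built from
$M$ with handles of index at least $n+1$. Equivalently, it is built from its
negative end with handles of index at most $n+1$.

\s\n{\bf Step 3.} Remove an open ball from the interior of $Z_M$. By
Lemma~\ref{lemma: destabilize}, the complement has an almost complex structure
which induces $\xi_u$ and $\eta$ on the ends and is standard along the side.
The almost contact structure on the new boundary sphere extends stably over the
ball, so we may glue in a Stein filling given by Theorem~\ref{thm: BCS}. The
result is still built from the negative end with handles of index at most
$n+1$. Do this for each $M$, and apply Theorem~\ref{thm: Eliashberg}.
\end{proof}

\section{A divisor which avoids an open set}\label{section: divisor}

Throughout this section $(X^{2n+2},\lambda)$ is a Liouville cobordism from
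$N\sqcup S$ to $Y$, where $(S,\alpha_S,f)$ is given by
Lemma~\ref{lemma: model}. We write $\xi$ for the contact structure on each end.
We assume that there are compact codimension zero submanifolds
$A\subset\op{int}(A')\subset N$, with $A$ containing a neighborhood of
$\bdry N$, such that:
\begin{enumerate}
\item[(D$_1$)] $X$ contains disjoint collars $([\frac12,1]\times N,\rho\alpha)$
and $([1,3]\times S,\rho\alpha_S)$ of its negative end, with
$\{1\}\times A'\subset Y$, and its side is $[\frac12,1]\times\bdry N$.
\item[(D$_2$)] There is a smooth function $b\colon N\to\R$, negative on $A$ and
positive outside $\op{int}(A')$, whose zero set $H$ is regular and of Stein
type with defining function $b$.
\end{enumerate}

\begin{prop}\label{prop: divisor}
There is a positive function $u\colon X\to\C$ which equals $f$ near
$\{1\}\times S$, and equals $1$ near $\{\frac12\}\times N$ and near
$[\frac12,1]\times A$.
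\end{prop}

We will take $u=e+s$, suitably cut off. Here $s$ is a random approximately
holomorphic section. The section $e$ is explicit; it is exponentially large
over $A$ and near the negative end, and it becomes exponentially small across
a hypersurface $T$. The difficulty is that $T$ meets the positive end.

\subsection{The almost complex structure}

Extend the function $h$ associated to $H$ over $N$. For small $\kappa>0$, define
functions $\Phi$ and $f$ on the two collars as follows:
\begin{align*}
\Phi&=\log\rho+\kappa(b+ih), & f&=1 &&\text{on }[\tfrac12,1]\times N,\\
\Phi&=\rho-2, & f(\rho,y)&=f(y) &&\text{on }[1,3]\times S.
\end{align*}
Set
$$\varphi=\op{Re}\Phi,\qquad\theta=d\Phi+i\lambda,\qquad T=\{\varphi=0\}.$$
When $\kappa=0$, the form $\theta$ is positive on $TX$ and on the symplectic
plane spanned by $\bdry_\rho$ and the Reeb vector field. Fix $\kappa>0$ so small
that this remains true and that $\varphi<0$ on $\{\frac12\}\times N$. The
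hypersurface $T$ meets $Y$ transversely along $\{1\}\times H$, which we also
call $H$.

Choose $\delta>0$ such that $\varphi<-3\delta$ on the negative end and on
$[\frac12,1]\times A$, while $\varphi>3\delta$ on $\{3\}\times S$ and on
$\{1\}\times(N-\op{int}(A'))$. We only use $\varphi$ where it is at most
$3\delta$, and we extend it from there to a function on $X$ which is larger
than $3\delta$ elsewhere.

\begin{lemma}\label{lemma: J}
There is a $d\lambda$-compatible almost complex structure $J$ on $X$ such that:
\begin{enumerate}
\item $J$ preserves $\xi\subset TY$;
\item $|\theta^{0,1}|\leq C|\varphi|$ near $T$;
\item $|\dbar f|\leq C|f|$ on the collars.
\end{enumerate}
\end{lemma}

\begin{proof}
On $[1,3]\times S$, take $J$ to be independent of $\rho$, to preserve $\xi$,
and to send $\rho\bdry_\rho$ to the Reeb vector field. Then $\theta$ is
complex-linear. Since $f$ is positive on $S$, we can arrange for $df|_\xi$ to be
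complex-linear along $f^{-1}(0)$. By Lemma~\ref{lemma: model}(1), $\dbar f$ then
vanishes along $f^{-1}(0)$, which gives (3).

Along $H$, split $TX=\xi\oplus\xi^\perp$ symplectically. On $\xi$ we have
$\theta=\kappa(db+i\,dh)$, which is complex-linear for a compatible structure
because $H$ is of Stein type. On the plane $\xi^\perp$ the form $\theta$ is
positive, and so it determines a complex structure. This defines $J$ along $H$.
Extend $J$ along $Y$ so that it preserves $\xi$, and along the rest of $T$ so
that $\theta$ is complex-linear. Both extension problems have contractible
fibers. Finally extend $J$ over $X$. Since $\theta^{0,1}$ vanishes along $T$, we
obtain (2).
\end{proof}

We use the metric $d\lambda(\cdot,J\cdot)$. It will be convenient to extend $X$
and all of these data slightly past $\bdry X$.

\subsection{Random sections}

Let $k$ be large. We regard functions on $X$ as sections of the trivial line
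bundle with the unitary connection $\nabla=d-ik\lambda$, and write $\bdry$ and
$\dbar$ for its complex-linear and antilinear parts. Note that $\nabla u=du$ at
a zero of $u$. Below, $C$ and $c$ denote positive constants which do not depend
on $k$.

We recall Donaldson's peak sections \cite[Section 2]{Do}. For $p\in X$, choose a
Darboux chart $z=(z_1,\dots,z_{n+1})$ centered at $p$ in which $J(p)$ is
standard, with bounds uniform in $p$. In this chart
$\lambda=\frac12\sum(x_jdy_j-y_jdx_j)+dh_p$. With a fixed cutoff function
$\chi$, set
$$\sigma_{p,0}=\chi(z)\exp\left(ikh_p-k|z|^2/4\right),\qquad
\sigma_{p,j}=\sqrt k\,z_j\,\sigma_{p,0}\quad(1\leq j\leq n+1).$$
Apart from the cutoff, these are holomorphic for the standard complex structure,
which differs from $J$ by $O(|z|)$. Hence each of them satisfies
\begin{equation}\label{eqn: peak}
|\sigma|+k^{-1/2}|\nabla\sigma|+k^{-1}|\nabla\nabla\sigma|+|\dbar\sigma|
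\leq Ce^{-ck\op{dist}(p,\cdot)^2}.
\end{equation}

Let $\Lambda$ be a maximal $k^{-1/2}$-separated subset of $X$, and let
$$s=\sum_{p\in\Lambda}\sum_{j=0}^{n+1}a_{p,j}\,\sigma_{p,j},$$
where the $a_{p,j}$ are independent and uniformly distributed in the unit disk
of $\C$. A ball of radius $Rk^{-1/2}$ with $R\geq1$ contains at most
$CR^{2n+2}$ points of $\Lambda$. Summing \eqref{eqn: peak}, we see that for all
values of the coefficients
\begin{equation}\label{eqn: bounds}
|s|\leq C,\qquad|\nabla s|\leq C\sqrt k,\qquad|\nabla\nabla s|\leq Ck,\qquad
|\dbar s|\leq C.
\end{equation}

Suppose $\op{dist}(x,p)\leq2k^{-1/2}$. Then $|\sigma_{p,0}(x)|\geq c$, and the
forms $\bdry z_j$ are nearly standard at $x$. It follows that the linear map
which sends $(a_{p,j})_j$ to its contribution to $(s(x),k^{-1/2}\bdry s(x))$ is
an isomorphism, bounded with bounded inverse. So if $E\subset T_xX$ is a complex
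subspace of complex dimension $r$, and $w$ is any section which does not depend
on the $a_{p,j}$, then
\begin{equation}\label{eqn: small ball}
\op{Prob}\left(|(w+s)(x)|\leq t_0,\ |\nabla(w+s)(x)|_E|\leq t_1\right)
\leq Ct_0^2\left(t_1/\sqrt k\right)^{2r}.
\end{equation}

On the collars, set $e=f\exp(-k\Phi)$. Then
\begin{equation}\label{eqn: de}
\nabla e=(df-kf\theta)\exp(-k\Phi).
\end{equation}
Choose cutoff functions such that $\chi_1=1$ on $(-\infty,\delta]$, $\chi_1=0$ on
$[2\delta,\infty)$, $\chi_2=0$ on $(-\infty,-2\delta]$, and $\chi_2=1$ on
$[-\delta,\infty)$. Define
$$u=\chi_1(\varphi)\,e+\chi_2(\varphi)\,s.$$

\subsection{Bad points}

Set
$$\ell=10k^{-1}\log k,\qquad L=(\log k)^2.$$
We call $\{|\varphi|\leq\ell\}$ the {\em layer}. Where $\varphi\geq\ell-C/k$, the
section $\chi_1e$ and its first two covariant derivatives are $O(k^{-8})$.

\begin{defn}
A zero $x$ of $u$ with $\varphi(x)\geq-\ell$ is {\em $X$-bad} if
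$|\nabla u(x)|\leq L$, and {\em $Y$-bad} if $x\in Y$ and
$|\nabla u(x)|_\xi|\leq L$.
\end{defn}

\begin{lemma}\label{lemma: no bad}
If $k$ is large and there are no bad points, then $du$ is positive at every zero
of $u$, and $du|_\xi$ is positive at every zero of $u$ in $Y$.
\end{lemma}

\begin{proof}
Let $u(x)=0$. If $\varphi(x)\leq\delta$, then $|e(x)|\leq C$ by
\eqref{eqn: bounds}.

Suppose first that $\varphi(x)<-\ell$. Then $|\exp(-k\Phi)|\geq k^{10}$, so
$|f|\leq Ck^{-10}$. Thus $x\in[1,3]\times S$, and $|df(x)|\geq c$. By
\eqref{eqn: de} and Lemma~\ref{lemma: J}(3), $|\bdry u|\geq ck^{10}$ and
$|\dbar u|\leq Ck$ at $x$.

In the layer, \eqref{eqn: de} and Lemma~\ref{lemma: J} give
$|\dbar e|\leq C(1+k\ell)|e|$, so $|\dbar u(x)|\leq C\log k$. If
$\varphi(x)>\ell$, then $|\dbar u(x)|\leq C$. In both cases the antilinear part
is less than $L/2$. Since $x$ is not bad, the complex-linear part is larger, both
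on $T_xX$ and, if $x\in Y$, on $\xi_x$.
\end{proof}

The next lemma says that a bad point is surrounded by a set of definite volume
on which $u$ is almost as degenerate. Write $(Z,E)=(X,TX)$ for an $X$-bad point
and $(Z,E)=(Y,\xi)$ for a $Y$-bad point.

\begin{lemma}\label{lemma: cell}
Let $x$ be a bad point. There is a set $\Omega\subset Z$ within distance $C/k$ of
$x$ on which
\begin{equation}\label{eqn: cell}
|u|\leq CL/k,\qquad|\nabla u|_E|\leq CL,
\end{equation}
and whose volume in $Z$ is at least $ck^{-w}$, where $w$ is as follows:
\begin{center}
\begin{tabular}{c|cc}
& $\varphi(x)>\ell$ & $|\varphi(x)|\leq\ell$\\ \hline
$X$-bad & $2n+2$ & $2n+4$\\
$Y$-bad & $2n+\frac32$ & $2n+\frac52$
\end{tabular}
\end{center}
\end{lemma}

\begin{proof}
In each case $\Omega$ is the image under the exponential map of $Z$ of a box in
$T_xZ$ consisting of vectors with $|v|\leq C/k$. For $v$ in the box, let
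$\gamma(t)=\exp_x(tv)$, $0\leq t\leq1$. Along $\gamma$ the function
$|\exp(-k\Phi)|$ changes by a bounded factor, and any fixed $1$-form $\zeta$
satisfies $\zeta(\dot\gamma)=\zeta_x(v)+O(k^{-2})$. By \eqref{eqn: bounds},
$\nabla s$ changes by $O(1)$ along $\gamma$.

\s\n{\em Case 1: $X$-bad, outside the layer.} Take all $v$ with $|v|\leq1/k$. Then
$\nabla u$ changes by $O(1)$ along $\gamma$, and \eqref{eqn: cell} follows by
integration.

\s\n{\em Case 2: $Y$-bad, outside the layer.} Take $v=v_1+v_2$, where
$v_1\in\xi_x$ has length at most $1/k$, and $v_2$ is a multiple of the Reeb vector
field of length at most $k^{-3/2}$. Again $\nabla u|_\xi$ changes by $O(1)$. The
Reeb component of $\dot\gamma$ is $O(k^{-3/2})$ and $|\nabla u|\leq C\sqrt k$, so
$|\nabla_{\dot\gamma}u|\leq CL/k$. This gives \eqref{eqn: cell}.

\s\n{\em Case 3: $X$-bad, in the layer.} Let $m=|\exp(-k\Phi(x))|$. We claim that
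\begin{equation}\label{eqn: m}
m|f(x)|\leq Ck^{-1/2},\qquad m\leq C\sqrt k.
\end{equation}
Indeed, $\nabla e(x)=\nabla u(x)-\nabla s(x)=O(\sqrt k)$. Evaluate
\eqref{eqn: de} on $\bdry_\rho$, where $df=0$ and $|\theta|\geq c$. This gives the
first inequality. Then \eqref{eqn: de} gives $m|df(x)|\leq C\sqrt k$, and the
second inequality follows because $|f|+|df|\geq c$.

Take $v=v_1+v_2$, where $v_1\in\ker\theta_x\cap\ker df_x$ has length at most
$1/k$, and $v_2$ is orthogonal to this subspace and has length at most $k^{-3/2}$.
The subspace has codimension at most $4$, so the box has volume at least
$ck^{-(2n-2)}k^{-6}=ck^{-2n-4}$. Along $\gamma$, both $\theta(\dot\gamma)$ and
$df(\dot\gamma)$ are $O(k^{-3/2})$, and therefore $m|f|\leq Ck^{-1/2}$.
Differentiating \eqref{eqn: de}, we obtain
\begin{multline*}
\nabla_{\dot\gamma}\nabla e=\exp(-k\Phi)\Big(\nabla_{\dot\gamma}df
-k\,df(\dot\gamma)\,\theta-k\,\theta(\dot\gamma)\,df\\
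-kf\,\nabla_{\dot\gamma}\theta+k^2f\,\theta(\dot\gamma)\,\theta\Big).
\end{multline*}
By \eqref{eqn: m}, each of the five terms is $O(1)$. So $\nabla u$ changes by
$O(1)$ along $\gamma$, and \eqref{eqn: cell} follows.

\s\n{\em Case 4: $Y$-bad, in the layer.} Here $f=1$ and $\nabla e=-k\theta e$. Set
$$\mu=\max\left(|\theta_x|_\xi|,\ k^{-1/2}\right).$$
We have $|e(x)|\leq C$ and $\nabla e(x)|_\xi=O(\sqrt k)$. Together these give
\begin{equation}\label{eqn: mu}
|e|\leq Ck^{-1/2}\mu^{-1}
\end{equation}
at $x$, and hence within distance $C/k$ of $x$. Take $v=v_1+v_2+v_3$, where:
\begin{itemize}
\item $v_1\in\xi_x\cap\ker\theta_x$ and $|v_1|\leq1/k$;
\item $v_2\in\xi_x$ is orthogonal to $\xi_x\cap\ker\theta_x$ and
$|v_2|\leq\mu^{-1}k^{-3/2}\leq1/k$;
\item $v_3$ is a multiple of the Reeb vector field and $|v_3|\leq\mu k^{-3/2}$.
\end{itemize}
Since $\mu\leq C$, the box has volume at least
$$ck^{-(2n-2)}\cdot\mu^{-2}k^{-3}\cdot\mu k^{-3/2}\geq ck^{-2n-5/2}.$$
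Along $\gamma$ we have
$$|\theta(\dot\gamma)|\leq Ck^{-3/2},\qquad|\theta|_\xi|\leq C\mu,\qquad
|\nabla u|\leq C\sqrt k/\mu\leq Ck.$$
By \eqref{eqn: mu},
$$\left|(\nabla_{\dot\gamma}\nabla e)|_\xi\right|
=\left|\left(k^2\theta(\dot\gamma)\,\theta
-k\nabla_{\dot\gamma}\theta\right)\big|_\xi\right||e|
\leq C\left(\sqrt k\,\mu+1\right)|e|\leq C.$$
The variation of $\xi$ along $\gamma$ contributes $O(|v||\nabla u|)=O(1)$. Hence
$|\nabla u|_\xi|\leq CL$ along $\gamma$. Finally, the Reeb component of
$\dot\gamma$ is $O(\mu k^{-3/2})$, because $k^{-2}\leq\mu k^{-3/2}$. Thus
$$|\nabla_{\dot\gamma}u|\leq CL/k+C\mu k^{-3/2}\cdot\sqrt k/\mu\leq CL/k,$$
which proves \eqref{eqn: cell}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop: divisor}}

Fix $p\in\Lambda$. Call a coefficient $a_{q,j}$ {\em near} if
$\op{dist}(p,q)\leq k^{-1/2}\log k$, and {\em far} otherwise. Let $u_p$ be obtained
from $u$ by setting the far coefficients to zero, and let $D_p$ be the ball of
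radius $2k^{-1/2}$ about $p$. By \eqref{eqn: peak}, $u-u_p$ and its covariant
derivative are $O(k^{-10})$ on $D_p$, whatever the coefficients are.

Let $\mathcal B_p$ be the event that, for some values of the far coefficients,
there is a bad point within distance $k^{-1/2}$ of $p$. This event depends only on
the near coefficients. We claim that
\begin{equation}\label{eqn: probability}
\op{Prob}(\mathcal B_p)\leq k^{-1/2}(\log k)^C.
\end{equation}

In the following estimates we suppress powers of $\log k$. By
\eqref{eqn: small ball}, the probability that $u_p$ satisfies \eqref{eqn: cell} at
a given point of $D_p\cap\{\varphi\geq-2\ell\}$ is at most $k^{-n-3}$ for $E=TX$,
and at most $k^{-n-2}$ for $E=\xi$. For each of the four cases of
Lemma~\ref{lemma: cell}, we consider a region which must contain $\Omega$. The
expected volume of the part of that region where $u_p$ satisfies \eqref{eqn: cell}
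is bounded as follows:
\begin{center}
\begin{tabular}{c|c|c|c|c}
case & region & its volume & expectation & $\op{vol}(\Omega)\geq$\\ \hline
1 & $D_p\cap\{\varphi\geq0\}$ & $k^{-n-1}$ & $k^{-2n-4}$ & $k^{-2n-2}$\\
2 & $Y\cap D_p\cap\{\varphi\geq0\}$ & $k^{-n-1/2}$ & $k^{-2n-5/2}$ &
$k^{-2n-3/2}$\\
3 & $D_p\cap\{|\varphi|\leq2\ell\}$ & $k^{-n-3/2}$ & $k^{-2n-9/2}$ & $k^{-2n-4}$\\
4 & $Y\cap D_p\cap\{|\varphi|\leq2\ell\}$ & $k^{-n-1}$ & $k^{-2n-3}$ &
$k^{-2n-5/2}$
\end{tabular}
\end{center}
In Case 4 we used the transversality of $T$ and $Y$. If $\mathcal B_p$ occurs, then
in one of the cases $u_p$ satisfies \eqref{eqn: cell} on $\Omega$, after increasing
$C$. In every row the expectation is smaller than $\op{vol}(\Omega)$ by a factor of
at least $k^{1/2}$. So Markov's inequality gives \eqref{eqn: probability}.

Each event $\mathcal B_p$ is independent of the family of all the others, with at
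most $d=C(\log k)^{2n+2}$ exceptions. The Lov\'asz local lemma
\cite[Corollary 5.1.2]{AS} states that if, in this situation,
$3(d+1)\op{Prob}(\mathcal B_p)\leq1$ for all $p$, then with positive probability
none of the events occurs. For large $k$ the hypothesis holds by
\eqref{eqn: probability}. Every point of $X$ is within distance $k^{-1/2}$ of
$\Lambda$, so there is a choice of coefficients with no bad points.

For this choice $u$ satisfies the conclusion of Lemma~\ref{lemma: no bad}. That
conclusion is unaffected if we multiply $u$ by a nowhere vanishing function. We
multiply by $\exp(k\chi_3(\varphi)\Phi)$, where $\chi_3=1$ on $(-\infty,-3\delta]$
and $\chi_3=0$ on $[-2\delta,\infty)$. The new function equals $f$ on
$\{\varphi\leq-3\delta\}$, which is a neighborhood of the negative end and of
$[\frac12,1]\times A$. Since $f=1$ on the collar of $N$, this proves
Proposition~\ref{prop: divisor}. \qed

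\section{Proof of Theorem~\ref{thm: main}}\label{section: proof}

Choose $A'$ and $A''$, obtained from $A$ by adding successively larger collars along
$\bdry A-\bdry N$. We take them inside the neighborhood where $\eta=\xi$, with
$A''\neq N'$. By Lemma~\ref{lemma: Stein type}, there is a hypersurface
$H\subset\op{int}(A')-A$ of Stein type which is isotopic in the collar to a parallel
copy of $\bdry A-\bdry N$. It separates $A$ from $N-\op{int}(A')$, so it has a
defining function $b$ as in (D$_2$). Let $(S,\alpha_S,f)$ be given by
Lemma~\ref{lemma: model}.

\s\n{\bf Step 1.} We construct a cobordism with the additional negative end $S$. Glue
$\overline{N'-A''}$ to the inverse of $\overline{N-A''}\sqcup S$ along their common
boundary. The result is a closed stably complex manifold of odd dimension, and so it
bounds \cite{Mi}. Hence there is a stably complex cobordism $X$ from
$(N,\xi)\sqcup S$ to $(N',\eta)$ which is a product near $A''$. After interior
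connected sums, $X-(A''\times[0,1])$ is connected.

By Lemma~\ref{lemma: destabilize}, the stable structure comes from an almost complex
structure which induces the given contact structures on the negative end and is
standard over $A''$. On $N'$ it induces an almost contact structure which is stably
homotopic to $\eta$ relative to $A''$. By Theorem~\ref{thm: BEM} we may take this to
be a contact structure $\xi_1$. Write $Y=(N',\xi_1)$. Since $S$ is overtwisted,
Theorem~\ref{thm: EM} makes $X$ into a Liouville cobordism from $N\sqcup S$ to $Y$
relative to $A''$.

We now arrange (D$_1$). Fix a contact form $\alpha$ for $\xi$, and rescale $\lambda$
so that $\lambda|_N$ is larger than $\alpha$. Extend $X$ downwards into the
symplectization of $N$ as far as $\rho=\frac12$. Do the same for $S$, after
multiplying $\alpha_S$ by a small constant. Over $A''$ the positive end is a graph in
the symplectization. Lower this graph so that it equals $\{\rho=1\}$ over $A'$, stays
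in $\{\rho\geq1\}$, and is unchanged near $\bdry A''-\bdry N$. This does not change
the contact structure on $Y$.

\s\n{\bf Step 2.} We fill the additional end. Let $u$ be the function given by
Proposition~\ref{prop: divisor}. By Lemma~\ref{lemma: genus}, for small
$\varepsilon$ the manifold $(X_u,\lambda+\varepsilon\beta)$ is a Liouville cobordism
from $N\sqcup S_f$ to $Y_u$. It is relative to $A$, because $u=1$ near
$[\frac12,1]\times A$. The contact form on $S_f$ is $\alpha_S+\varepsilon\beta$, so we
can glue in the Liouville domain of Lemma~\ref{lemma: model}(2). We obtain a Liouville
cobordism from $(N,\xi)$ to $(Y_u,\xi_u)$ relative to $A$.

\s\n{\bf Step 3.} Proposition~\ref{prop: return} gives a Liouville cobordism relative
to $A$ from $(Y_u,\xi_u)$ to $(N',\xi')$, where $\xi'$ is homotopic to $\eta$ relative
to $A$. Stacking it on the cobordism of Step 2 completes the proof. \qed

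\section{Proofs of the applications}\label{section: applications}

Any compact almost contact manifold $(M,\eta)$ lies in a closed one. Indeed, $\eta$ is
an almost complex structure on $[0,1]\times M$, and we can take the smoothed boundary
of this product. We denote it by $DM$.

\subsection{Proof of Theorem~\ref{thm: extension}}

Let $K_1\subset M$ be a compact set containing $K$, and let $M_1$ be a compact
codimension zero submanifold containing $K_1$ in its interior. Choose a compact
neighborhood $A\subset\op{int}(M_1)$ of $K$ with smooth boundary, so small that a
neighborhood of $A$ embeds in the boundary $N$ of a Liouville domain.

Apply Theorem~\ref{thm: main} with $N'=DM_1$, and stack the resulting cobordism on the
filling of $N$. We find that the almost contact structure on $DM_1$ is homotopic
relative to $A$ to a Liouville fillable contact structure. Restrict the homotopy to
$M_1$ and cut it off away from $K_1$. This deforms $\eta$, relative to $K$, to an almost
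contact structure on $M$ which is a subfillable contact structure near $K_1$.

Now repeat the argument along an exhaustion $K\subset K_1\subset K_2\subset\cdots$ of
$M$. The homotopies are eventually constant on each compact set, so they can be
concatenated. The limit is a subfillable contact structure. \qed

\subsection{Proof of Theorem~\ref{thm: sutured}}

We first note that a Liouville cobordism $X$ from $N$ to $N'$, relative to a
neighborhood of their common convex boundary, induces a homomorphism of unital algebras
\begin{equation}\label{eqn: functoriality}
HC(N')\to HC(N).
\end{equation}
To see this, pass to sutured boundaries inside the given neighborhood, and choose adapted
contact forms which agree near the boundary. Complete $X$ at its two ends, and attach the
symplectization of the Top, Bottom and Side of \cite[Section 2.4]{CGHH}. On this last
region, choose the almost complex structure to be tailored and $\R$-invariant. The bounds
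on the $\tau$- and $t$-coordinates in \cite[Section 5]{CGHH} concern this region only, and
they apply as they do for the cobordisms of \cite[Section 6.2]{CGHH}. Gromov compactness
therefore holds, and \eqref{eqn: functoriality} is defined as in the closed case.

In particular, $HC(N)\neq0$ implies $HC(N')\neq0$. Since the contact homology of a disjoint
union is the tensor product, each component of $N'$ then has nonzero contact homology.

\s\n{\bf Proof of (1).} Identify $\nu=\bdry M\times[-1,1]$ with a collar of
$\bdry M=\bdry M\times\{1\}$. If $HC(M,\Gamma,\xi)\neq0$, cut $M$ along the inner boundary
of such a collar. Then \cite[Corollary 1.11]{CGHH} shows that $HC(\nu)\neq0$.

Conversely, suppose $HC(\nu)\neq0$. We may assume that $\eta$ is the invariant contact
structure on $\nu$. Let $M'$ be the union of $\nu$ with the closure of $DM-M$. This is a
compact almost contact manifold, with boundary $\bdry M\times\{-1\}$ and collar $\nu$. Set
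$$N=\nu,\qquad N'=M\sqcup M',\qquad
A=\bdry M\times\left([-1,-\tfrac12]\cup[\tfrac12,1]\right),$$
where the upper half of $A$ is viewed in $M$ and the lower half in $M'$.
Theorem~\ref{thm: main} and \eqref{eqn: functoriality} give a contact structure on
$M\sqcup M'$ with nonzero contact homology. Its restriction to $M$ is the required $\xi$.

\s\n{\bf Proof of (2).} Suppose $M$ embeds in a closed contact manifold with nonzero contact
homology. Cutting along $\bdry M$ and applying \cite[Corollary 1.11]{CGHH}, we get
$HC(M)\neq0$.

Conversely, suppose $HC(M)\neq0$. Let $N=M\cup(\bdry M\times[0,1])$ be obtained by attaching
an invariant collar. Then $N$ is contactomorphic to $M$. Set
$$N'=DN\sqcup N,\qquad
A=\left(M\cup(\bdry M\times[0,\tfrac13])\right)\sqcup\left(\bdry M\times[\tfrac23,1]\right),$$
where the first part of $A$ is viewed in $DN$ and the second in $N$. Theorem~\ref{thm: main}
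and \eqref{eqn: functoriality} give a contact structure on the closed manifold $DN$ which
extends the given one on $M$ and has nonzero contact homology. \qed

\end{document}
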